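\documentclass[a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Var}{Var}

\title{Fluctuations of infinite-bin models and sparse Barak-Erd\H{o}s graphs to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

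\begin{document}
\maketitle

\begin{abstract}
In this article, we study infinite-bin models whose move distribution is spread over about $N$ values. We prove that the cumulant generating function, the diffusion constant and the speed of the front have asymptotic expansions to every order in $1/L$, where $L=\log N+3\log L$. The term of order $L^{-3}$ agrees with the prediction of Brunet, Derrida, Mueller and Munier. We compute the next term, which involves a Jacobi theta function. It yields a correction to the relation between diffusion constant and speed that is the same for all these models. The results apply to the longest path in a Barak-Erd\H{o}s graph of parameter $p\to0$.
\end{abstract}

\section{Introduction and main results}

This article develops a perturbation theory, valid to all orders, for the fluctuations of a family of random fronts of Fisher-KPP type. The fronts are those of the infinite-bin models of Foss and Konstantopoulos \cite{FK}. They include a branching random walk with selection and the longest path in Barak-Erd\H{o}s graphs \cite{BE}.

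Brunet and Derrida \cite{BD} predicted that a front made of $N$ particles is slower than its mean-field limit by an amount of order $(\log N)^{-2}$. With Mueller and Munier \cite{BDMM}, they described its position on the time scale $(\log N)^3$ as a L\'evy process, whose jumps are caused by rare particles running far ahead. This picture gives the leading order of the fluctuations and a second correction to the speed. Mallein and Ramassamy \cite[Remark 1.5]{MR2} asked for a proof of that correction for the uniform infinite-bin model.

A jump needs a time of order $(\log N)^2$ to develop. Successive jumps therefore interact, and the L\'evy picture can only be the first term of an expansion. We prove that this expansion exists, and we compute its second term. We begin with the statement for graphs, then turn to general infinite-bin models and to earlier work.

\subsection{Barak-Erd\H{o}s graphs}

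In the Barak-Erd\H{o}s graph on $\{1,\dots,n\}$, each pair $i<j$ carries an edge from $i$ to $j$ independently with probability $p$. Let $L_n(p)$ be the length of its longest path, and set
\[
C(p)=\lim_{n\to\infty}\frac{\E L_n(p)}n,\qquad \sigma^2(p)=\lim_{n\to\infty}\frac{\Var L_n(p)}n .
\]
Newman \cite{N} showed that $C(p)\sim ep$ as $p\to0$. Mallein and Ramassamy found the next term \cite{MR1} and proved that $C$ is analytic on $(0,1]$ \cite{MR2}. We refer to \cite{FKMR} for a survey.

Our formulas involve the function
\[
\Theta(t)=\sum_{k\ge2}(-1)^kk^2e^{-(k^2-1)t},\qquad t>0,
\]
which is the tail of a sum of independent exponential variables with rates $k^2-1$, $k\geq2$, and the number
\[
d=3-\frac{12}{\pi^2}\sum_{k\ge2}\frac{1+\frac12+\dots+\frac1{k-1}}{k(k-1)^2}\int_0^\infty\Theta(t)^k\,dt .
\]
As $\int\Theta^k\le\int\Theta=3/4$, we have $2.3<d<3$.

\begin{theorem}\label{thm:BE}
Let $L$ be the large solution of $e^L=L^3/p$. As $p\to0$, both $C(p)/p$ and $\sigma^2(p)/p$ have asymptotic expansions to all orders in powers of $1/L$. With the constant $c$ given by \eqref{eq:c} for $f=f_*$, they begin with
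\[
\frac{C(p)}{ep}=1-\frac{\pi^2}{2L^2}+\frac{\pi^2c}{L^3}+\cdots,\qquad
\frac{\sigma^2(p)}{ep}=\frac{\pi^4}{3L^3}\Big(1+\frac{d-3c}{L}+\cdots\Big).
\]
\end{theorem}

\subsection{The infinite-bin model}

Balls lie in bins indexed by $\mathbb Z$. The non-empty bins form a half-line, whose right end is the \emph{front}. A move of type $k$ puts a new ball one bin to the right of the $k$th rightmost ball. The types of successive moves are i.i.d.\ with law $\mu$. We consider the laws
\[
\mu(\{1,\dots,k\})=f(k/N),
\]
where $N$ is a large real number and the profile $f$ is fixed. We assume throughout that:
\begin{itemize}
\item $f$ is non-decreasing and $1$-Lipschitz, $f(0)=0$, $f'(0)=1$, and $1-f$ decays exponentially;
\item $f$ is smooth, with bounded derivatives of all orders, on each of $[0,1]$ and $[1,\infty)$.
\end{itemize}
Let $Z_m$ be the front after $m$ moves, when initially bin $0$ is the front and holds infinitely many balls.

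For $f(u)=u\wedge1$ and integer $N$, the law $\mu$ is uniform. The model is then the branching random walk with selection of Aldous and Pitman \cite{AP}. For
\[
f_*(u)=1-e^{-u}\quad\text{and}\quad N=-1/\log(1-p),
\]
the law $\mu$ is geometric, and $Z_m-1$ is distributed as $L_m(p)$ by the coupling of \cite{FK}.

We define the speed, the diffusion constant and, for $\theta\ge0$, the cumulant generating function by
\[
V_N=\frac Ne\lim_{m}\frac{\E Z_m}m,\quad D_N=\frac Ne\lim_m\frac{\Var Z_m}m,\quad
\Lambda_N(\theta)=\frac Ne\lim_m\frac{\log\E e^{\theta Z_m}}m .
\]
These limits exist by Lemma \ref{lem:add}. Let $L$ be the large solution of $e^L=NL^3$.

\begin{theorem}\label{thm:main}
There are functions $\Lambda_3,\Lambda_4,\dots$, analytic in the unit disc, such that for every $K\geq3$,
\[
\Lambda_N(\theta)=\theta-\frac{\pi^2\theta}{2L^2}+\sum_{k=3}^K\frac{\Lambda_k(\theta)}{L^k}+O(L^{-K-1})
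\]
as $N\to\infty$, locally uniformly in $\theta\in[0,1)$. Moreover,
\[
V_N=1-\frac{\pi^2}{2L^2}+\sum_{k=3}^K\frac{\Lambda_k'(0)}{L^k}+O(L^{-K-1}),\qquad
D_N=\sum_{k=3}^K\frac{\Lambda_k''(0)}{L^k}+O(L^{-K-1}).
\]
\end{theorem}

Thus the substitution of $L$ for $\log N$ accounts for every occurrence of $\log\log N$. The first terms of $V_N$ answer the question of \cite{MR2}.

The next two coefficients depend on $f$ through a single number. Lemma \ref{lem:wave} constructs a decreasing travelling wave $\Phi$ with
\begin{equation}\label{eq:wave}
-\Phi'(\xi)=e^{-1}f(\Phi(\xi-1)),\qquad e^\xi\Phi(\xi)=\alpha_0\xi+\alpha_1+o(1)\ \text{ as }\xi\to\infty,
\end{equation}
where $\alpha_0>0$. The number $\fa(f)=\log\alpha_0+\alpha_1/\alpha_0$ is unchanged when $\Phi$ is translated. With $\gamma$ denoting Euler's constant, we set
\begin{equation}\label{eq:c}
c=\fa(f)+\fa(f_*)+\gamma+\log\frac{e-1}{2e\pi^2}-\frac13-\frac1{e-1}.
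\end{equation}

\begin{theorem}\label{thm:coef}
We have
\[
\Lambda_3(\theta)=\pi^2\theta P(\theta),\qquad
\Lambda_4(\theta)=\pi^2\theta\Big(\frac{31\pi^2}{72}-\frac32\big(P(\theta)-1\big)^2-Q(\theta)\Big),
\]
where, with $\psi=\Gamma'/\Gamma$ and $\mathrm B$ the beta function,
\[
P(\theta)=c+\psi(1)-\psi(1-\theta),\qquad
Q(\theta)=2\sum_{k\ge2}\frac{\mathrm B(k-1,1-\theta)}{k(k-1)}\int_0^\infty\Theta(t)^k\,dt .
\]
\end{theorem}

Since $d=3-6Q'(0)/\pi^2$, these two theorems contain Theorem \ref{thm:BE}. Eliminating $c$ gives a relation in which $f$ no longer appears.

\begin{corollary}
For every profile $f$,
\[
D_N=\frac\pi3\big(2(1-V_N)\big)^{3/2}\Big(1+\frac dL+O(L^{-2})\Big).
\]
\end{corollary}

For $n\geq2$, the derivative $\Lambda_3^{(n)}(0)=\pi^2n!\sum_kk^{-n}$ is the value predicted in \cite{BDMM} for the $n$th cumulant. We know of no prediction for $\Lambda_4$.

The $(\log N)^{-2}$ correction to the speed was proved by B\'erard and Gou\'er\'e \cite{BG} for branching random walks with selection. For the noisy Fisher-KPP equation it is due to Mueller, Mytnik and Quastel \cite{MMQ}, with an error $O(\log\log N/(\log N)^3)$. The work closest to ours is that of Maillard \cite{M}, which builds on \cite{BBS}. He obtained the L\'evy limit for branching Brownian motion with selection, from a prepared initial condition and over times of order $(\log N)^3$. This corresponds to $\Lambda_3$.

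Our proof has three ingredients. First, the bulk of the front follows a smooth random path $z$. We describe it by matched inner and outer expansions, a method used for the deterministic equation in \cite{NRR,G}. Second, a change of measure gives a family of identities for the law of $z$, with errors smaller than any prescribed power of $1/L$. They combine product martingales, which go back to McKean \cite{McK}, with the idea of \cite{BBD} of testing the nonlinear term against solutions of the linear equation. Third, these identities form a contracting linear system that depends polynomially on $1/L$.

\begin{remark}
We make no claim about $\theta<0$ or about the convergence of the series. We justify differentiating the expansion at $\theta=0$ only up to order two.
\end{remark}

\paragraph*{Outline of the paper} Section \ref{sec:typ} contains rough probabilistic estimates. In Section \ref{sec:app} we build approximate solutions of the mean-field equation, and in Section \ref{sec:flux} we use them to derive the identities. Theorem \ref{thm:main} is proved in Section \ref{sec:all} and Theorem \ref{thm:coef} in Section \ref{sec:coef}.

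\section{Typical trajectories}\label{sec:typ}

From now on moves occur in continuous time at rate $N/e$, and $(\cF_t)$ is the natural filtration. Let $Nu_n(t)$ be the number of balls in bins of index at least $n$. It increases by one at rate $(N/e)f(u_{n-1}(t))$. We follow the position $F(t)=\max\{n:u_n(t)\ge1\}$.

The initial configuration is arbitrary and may contain an infinite bin. All estimates are uniform in it. We relabel the bins so that
\begin{equation}\label{eq:norm}
1\le\max_ne^n(u_n(0)\wedge1)<e .
\end{equation}
Since $f(u)\le u\wedge1$, Gronwall's lemma gives
\begin{equation}\label{eq:crude}
\E e^{F(t)}\le\sum_ne^n\E[u_n(t)\wedge1]\le CLe^t .
\end{equation}

Put $\eps=1/L$. We fix a small $\eps_0$, let $\eps$ range over $[\eps_0/4,\eps_0]$, and put $\ell=(\log\eps_0)^2$. A quantity is \emph{negligible} if it is $O(\eps^k)$ for every $k$. We use the coordinates
\[
x=n-vt,\quad s=\eps^2t,\quad U_n(t)=e^xu_n(t),
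\]
where
\begin{equation}\label{eq:v}
v=\frac{\sin\pi\eps}{\pi\eps}e^{\pi\eps\cot\pi\eps-1}=1-\frac{\pi^2\eps^2}2+\frac{7\pi^4\eps^4}{72}+O(\eps^6).
\end{equation}

We fix $\theta_0\in(0,1)$ and choose the other parameters in the following order.
\begin{enumerate}
\item A large integer $K$, then an integer $M\geq K$ given by Proposition \ref{prop:good}. We put $J=30M$, $T=100M|\log\eps_0|$, $I_j=[\ell-jT,\ell+jT]$ and $I_*=I_{K+2}$.
\item A small $\delta>0$.
\item A large integer $q$, and $b\in(\frac12,1)$ so close to $1$ that $c_b=\pi^2(b^{-2}-1)/2$ satisfies $\exp(c_b(|I_*|+3))\le\eps_0^{-\delta}$.
\end{enumerate}
Constants $C$ and $c'>0$ may depend on all these parameters. However, the exponent in $L^C$ depends only on $f$ and $\theta_0$.

When $u$ is small, the drift of $U_n$ is $U_{n-1}-vU_n$. Let $X_t=x+\Pi_t-vt$, with $\Pi$ a Poisson process of rate one. The fundamental solution of this linear equation, restricted to an interval $I$ of values of $x$, is
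\[
k^I_t(x,y)=e^{(1-v)t}\,\P(X\text{ stays in $I$ until time }t,\ X_t=y).
\]

\begin{lemma}\label{lem:kernel}
Let $I$ have length $R\in[L/2,2L]$ and let $t\le2\ell L^2$. Then
\[
k^I_t(x,y)\le L^C\exp\big(\tfrac{\pi^2}2(L^{-2}-R^{-2})t\big).
\]
The reverse inequality holds with $L^{-C}$ if $t\ge L^2$, $y-x+vt\in\mathbb Z$, and $x,y\in I$ are at distance at least $3$ from the ends of $I$.
\end{lemma}

\begin{proof}
Let $\phi=\pi/(R\pm4)$ and define $r=O(\eps^2)$ by $e^r\sin\phi=v\phi$. Then $e^{rX_t+\lambda t}\sin(\phi(X_t-x_0))$ is a martingale for some $\lambda=\phi^2/2+O(\eps^4)$. Optional stopping, with an arch of the sine exceeding $I$ by $2$ on each side, gives the upper bound. With an arch shorter by $2$ on each side, it shows that $X$ stays at distance $2$ from the ends with probability at least $c'\eps e^{-\lambda t}$.

It remains to join such a point to $y$ inside $I$, with probability at least $L^{-C}$. We use two legs of duration $\eta L^2/\log L$, for a small constant $\eta$, meeting within distance $1$ of the centre of $I$. On each leg the number $k$ of jumps is prescribed, and it has probability at least $L^{-C}$ by Stirling's formula. Given $k$, cut the leg into $k$ equal parts and permute them cyclically. This shows that, with probability at least $1/k$, the path deviates from its chord by at most $1$ on a chosen side. We choose the side of the nearer end of $I$. A deviation of $L/10$ has probability less than $1/(2k)$ by the Dvoretzky-Kiefer-Wolfowitz inequality.
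\end{proof}

We use the lemma through Duhamel's formula. Suppose that $|I|\le L+2\ell^2$, that $Y_n'\le Y_{n-1}\mathbf 1_{\{x-1\in I\}}-vY_n+\eta$ while $x\in I$, and that $Y_n\le\eta$ when bin $n$ enters $I$. Then
\begin{equation}\label{eq:duh}
Y_n(t)\le\sum_mk^I_{t-t'}(m-vt',n-vt)\,Y_m(t')+L^C\eta .
\end{equation}

Let $\cG$ be the event that the following hold for all $t\le2\ell L^2$ and $n\ge1$.
\begin{enumerate}
\item[(G1)] $U_n(t)\le\eps^{-2M}$, and at most $N$ moves occur between consecutive integer times. In particular $u_n(t)\le L^3$.
\item[(G2)] If $-2\ell\le x\le L-2\ell$ and $t'=\lceil t\rceil-1\geq0$, then
\[
e^x\Big|u_n(t)-u_n(t')-e^{-1}\int_{t'}^tf(u_{n-1})\Big|\le e^{-\ell/8}.
\]
\item[(G3)] $U_n(t)\ge\eps^M$ if $x=bL$ and $2\le s\le\min I_*$.
\end{enumerate}

Let $t_0\ge L^2\min I_*$ be an integer. A \emph{slowdown} is a bounded deterministic function $w_n(t)$ that vanishes for $t<t_0$, is at least $-e^{-\ell/4}$ everywhere, and is at most $e^{-\ell/4}$ for $x\le L-\ell$. Under $\P^w$, the rate at which bin $n$ receives balls is multiplied by $e^{-w_n(t)}$.

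\begin{proposition}\label{prop:good}
If $M$ is large enough in terms of $K$, then $\P(\cG^c)\le\eps^K$. There is an event $\cG_0\in\cF_{t_0}$ with $\P(\cG_0^c)\le\eps^K$, on which $\P^w(\cG^c\mid\cF_{t_0})\le\eps^K$ for every slowdown. Finally, for $t\le2\ell L^2$ and $\theta\in[0,\theta_0]$,
\begin{equation}\label{eq:mom}
\E[e^{F(t)-vt};\cG]\le L^C,\qquad\E[e^{\theta(F(t)-vt)};\cG^c]\le L^C\eps^{(1-\theta_0)K}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\cG_0$ be the event that (G1)--(G3) hold until $t_0$, with $\eps^{-M}$ in place of $\eps^{-2M}$.

\emph{Upper bound.} The number of moves is controlled by a Poisson tail bound. Start, under $\P$ or $\P^w$, from a time at which $e^x(u_n\wedge1)\le B$ for all $n$, where $1\le B\le\eps^{-M}$. Let $t_*$ be the first time a ball has $x>L+\ell^2$. By \eqref{eq:duh} on $[0,L+\ell^2]$,
\[
\E[e^x(u_n(t)\wedge1);t<t_*]\le L^CB .
\]
Integrating the rate at which balls are created beyond $L+\ell^2$ gives $\P(t_*\le2\ell L^2)\le L^CBe^{-\ell^2}$. Apply Markov's inequality at integer times, and recall that $u_n$ is non-decreasing in $t$. We get $U_n\le B\eps^{-M}/e$ for all $n\geq1$ and all times, outside an event of probability $L^C\eps^M$. We use this with $B=e$ at time $0$ and with $B=\eps^{-M}$ at time $t_0$.

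\emph{Fluctuations.} Stop the process when (G1) fails. Under $\P^w$, and for $x\le L-2\ell$, the drift of $u_n$ differs from $e^{-1}f(u_{n-1})$ by $O(\eps^{-2M}e^{-x-\ell/4})$. Over a unit of time, its martingale part has variance $O(\eps^{-2M}e^{-x}/N)$. By Doob's inequality, (G2) fails with negligible probability.

\emph{Lower bound.} Only $\P$ is concerned. Let $n_0\ge0$ attain the maximum in \eqref{eq:norm}, and let $C_1$ be a large constant. While $u_{n_0}$ is small, $Nu_{n_0}$ dominates a Yule process of rate $1/4$. So for some $t_1=O(\log L)$ we have $Nu_{n_0}(t_1)\ge L^{2C_1}$ with probability at least $1-\eps^{K+1}$.

Let $m$ be the point of $[L^{2C_1}/N,L^{-2C_1}]$ closest to $e^{-n_0}$. Then $u_{n_0}(t_1)\ge m$, and $x_1=n_0-vt_1+\log m$ is $O(\log L)$. The interval
\[
I=[x_1+C_1\log L,\ x_1+\log N-C_1\log L]
\]
contains $n_0-vt_1$ and $bL$, both far from its ends. The exponential martingale of $Nu_n$ with parameter $-\eps^3$ shows that, outside an event of negligible probability, every bin visiting $I$ satisfies
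\[
u_n(t)\ge u_n(t_1)+\frac{1-C\eps^3}e\int_{t_1}^t(u_{n-1}\wedge\eps^3)-\frac{L^4}N .
\]
Consider the corresponding linear equation restricted to $I$, started from the mass $m$ at $n_0$. By Lemma \ref{lem:kernel} its solution is at most $L^{C-C_1}\le\eps^3$. By induction on $n$, it is therefore a lower bound for $u_n$. For $x=bL$ and $s\ge2$ this gives
\[
U_n(t)\ge e^{x_1}(L^{-C}-L^{C-C_1}),
\]
which proves (G3).

Finally, $\cG\subset\{t_*>t\}$ and $\E[e^{F(t)-vt};t<t_*]\le L^C$. The second bound in \eqref{eq:mom} follows from H\"older's inequality, using \eqref{eq:crude} on $\{t_*\le t\}$.
\end{proof}

\section{Approximate solutions of the mean-field equation}\label{sec:app}

In our coordinates the mean-field equation is
\begin{equation}\label{eq:mf}
\eps^2\partial_su-v\,\partial_xu=e^{-1}f(u(x-1,s)).
\end{equation}
We put $f(u)=u$ for $u<0$, and $S(u)=u-f(u)=O(u^2)$.

Below, $\Omega$ is either $\ell$ or $\eps_0^{-\delta}$, and $Y\lesssim Y'$ means $|Y|\le C\Omega^CY'$. The exponent may depend on $K$, $M$ and the order of a derivative, but not otherwise on $\delta$, $b$ or $q$. For $\Omega=\eps_0^{-\delta}$ only finitely many such factors occur, and we choose $\delta$ so that they are at most $\eps^{-1/4}$. When a formal series in $\eps$ is evaluated, it is truncated to the powers less than $J$.

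\subsection{The inner expansion}

Let $\cE$ be the space of continuous functions $k$ that grow at most polynomially at $-\infty$, and for which $e^\xi k(\xi)$ is a polynomial plus an exponentially small term at $+\infty$. We call this polynomial the \emph{polynomial part} of $k$.

\begin{lemma}\label{lem:wave}
There is a solution of \eqref{eq:wave} with $\Phi,\Phi'\in\cE$, $\Phi'<0$ and $\Phi(0)=1$. For every $k\in\cE$, the equation
\[
y'(\xi)+e^{-1}f'(\Phi(\xi-1))\,y(\xi-1)=k(\xi)
\]
has a solution with $y,y'\in\cE$ and $y(0)=0$.
\end{lemma}

\begin{proof}
The map $\Phi\mapsto e^{-1}\int_{\xi-1}^\infty f(\Phi)$ is monotone. Since $f(u)\le u\wedge1$, it preserves the bound $\Phi(\xi)\le(\xi+2)e^{-\xi}$ on $[0,\infty)$. For large $B$, the function $e^{-\xi}(\xi-B\sqrt\xi)\mathbf 1_{\{\xi\ge B^2\}}$ is a subsolution. Indeed, after multiplication by $e^\xi$, convexity gains $c'B\xi^{-3/2}$, while $S$ loses $O(\xi^2e^{-\xi})$. Monotone iteration gives a fixed point equivalent to $\xi e^{-\xi}$. It is strictly decreasing, with $\Phi'\to-1/e$ at $-\infty$, and we translate it so that $\Phi(0)=1$.

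The function $f'(\Phi)$ is integrable at $-\infty$. Hence the linear equation can be solved on some half-line $(-\infty,-R]$, by contraction in a polynomially weighted norm. The solution extends to the right by steps of length one. The function $\tilde y=e^\xi y$ satisfies
\[
\tilde y'(\xi)=\int_{\xi-1}^\xi\tilde y'+e^\xi k(\xi)+O(\xi e^{-\xi})\,\tilde y(\xi-1)\qquad\text{as }\xi\to\infty .
\]
This is a renewal equation for the uniform law on $[0,1]$, whose renewal density converges exponentially fast to $2$. Gronwall's lemma shows that $\tilde y$ grows at most polynomially, and then the renewal formula gives $y,y'\in\cE$. The same argument applies to $\Phi$. Finally, $\Phi'$ solves the homogeneous equation, so we can subtract a multiple of it to get $y(0)=0$. This also removes a possible jump of $y'$ at $1$.
\end{proof}

Given a path $z(s)$, we look for a solution of \eqref{eq:mf} of the form $\Psi(x-z;z',z'',\dots)$. This means that
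\[
\eps^2\sum_{i\ge1}z^{(i+1)}\frac{\partial\Psi}{\partial z^{(i)}}-(v+\eps^2z')\,\partial_\xi\Psi=e^{-1}f(\Psi(\xi-1)).
\]
Lemma \ref{lem:wave} solves this order by order, as a formal series $\Psi=\Phi+\sum_{j\ge2}\eps^j\Psi_j$. Each $\Psi_j$ is a polynomial in $z',z'',\dots$, whose coefficients vanish at $0$ and belong to $\cE$ together with their derivatives.

If $z^{(i)}\lesssim1$ and $|\xi|\le4\ell$, then $\Psi-\Phi\lesssim\eps^2\min(\Phi,|\xi|)$. So $\Psi$ is positive and lies on the same side of $1$ as $\Phi$. Taylor's formula for $f(\Psi)$ is therefore valid even if $f$ has a corner at $1$.

Let $\Pi$ now denote the polynomial part of $\Psi$. Nonlinear terms have no polynomial part, so $U=e^z\Pi(x-z)$ formally solves
\begin{equation}\label{eq:lin}
\eps^2\partial_sU=\fm(\partial_x)U,\qquad\fm(r)=e^{-r}+vr-v .
\end{equation}
Its value and slope at $x=0$ are
\begin{equation}\label{eq:cauchy}
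\sigma[z]=e^z\big(\alpha_1-\alpha_0z+O(\eps^2)\big),\qquad\varphi[z]=e^z\big(\alpha_0+O(\eps^2)\big).
\end{equation}
All coefficients inside the brackets are polynomials in $z,z',\dots$

\subsection{The outer expansion}

Put $U=L\,G(X,s)$ with $X=\eps x$, and write $\omega$ for $\partial_s$. Successive Euclidean divisions by $r^2+\pi^2-2\omega$ give a unique factorization
\[
\eps^{-2}\fm(\eps r)-\omega=\tfrac12(1+O(\eps))\big((r-\sd)^2-\rho\big).
\]
Here $\sd$ and $\rho=2\omega-\pi^2+\cdots$ are formal series in $\eps$ whose coefficients are polynomials in $\omega$. By the symmetry $(\eps,r)\mapsto(-\eps,-r)$, the series $\sd$ is odd and $\rho$ is even. By \eqref{eq:v}, $\fm$ vanishes at $1-\pi\eps\cot\pi\eps\pm i\pi\eps$. Hence
\begin{equation}\label{eq:zero}
\rho=-\pi^2\quad\text{and}\quad\sd=\pi^2\eps/3+O(\eps^3)\qquad\text{at }\omega=0 .
\end{equation}

Let $\Sh(X)=\sinh(X\sqrt\rho)/\sqrt\rho$. We use two pairs of formal solutions of \eqref{eq:lin}, a direct one and an adjoint one:
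\begin{align*}
\text{(D)}\quad&H(X)=e^{\sd(X-b)}\frac{\Sh(X)}{\Sh(b)},&&\tilde H(X)=e^{\sd X}\frac{\Sh(b-X)}{\Sh(b)},&&0\le X\le b,\\
\text{(A)}\quad&H(X)=e^{\sd(X-1)}\frac{\omega\Sh(X)}{\Sh(1)},&&\tilde H(X)=e^{\sd X}\frac{\Sh(\frac12-X)}{\Sh(\frac12)},&&0\le X\le1 .
\end{align*}
Let $c_0=c_b$ in case (D) and $c_0=1$ in case (A). A function of $\omega$ is \emph{tempered} if it is analytic for $\Re\omega>-c_0$ and bounded there by $C(1+|\omega|+(\Re\omega+c_0)^{-1})^C$.

The coefficients of $H$, $\tilde H$ and their derivatives in $X$ are tempered, uniformly in $X$. So are the coefficients of $\partial_XH(0)$ divided by the leading one, $\partial_XH_0(0)$. In case (A) this uses \eqref{eq:zero}, which makes $\Sh(1)$ divisible by $\omega$ at every order.

By Laplace inversion along $\Re\omega=-c_0+1/(1+t)$, a tempered function acts as a differential operator followed by convolution with a kernel
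\begin{equation}\label{eq:temp}
O\big((1+t)^Ce^{-c_0t}\big)\mathbf 1_{\{t>0\}} .
\end{equation}

At $\eps=0$, the function $1/\Sh(b)$ is the Laplace transform of
\begin{align*}
h_b(t)&=\frac{\pi^2}{b^3}e^{\pi^2t/2}\sum_{k\ge1}(-1)^{k-1}k^2e^{-k^2\pi^2t/(2b^2)}\\
&=\sqrt{2/\pi}\;t^{-5/2}e^{\pi^2t/2}\sum_{k\geq1\text{ odd}}(k^2b^2-t)e^{-k^2b^2/(2t)} .
\end{align*}
By the product formula for $\sinh$, $e^{c_bt}h_b(t)$ is a multiple of the distribution function of a sum of exponential variables. It is thus positive and non-decreasing. The two series show that
\begin{equation}\label{eq:h}
h_b^{(k)}=O(\ell^{2k}h_b)\text{ on }[1/\ell,\infty),\qquad h_b^{(k)}\text{ is negligible on }(0,1/\ell].
\end{equation}
All this includes $b=1$, for which $h_1(t)=\pi^2(1-\Theta(\pi^2t/2))$.

\subsection{Matching}

\begin{proposition}\label{prop:app}
Let $\beta$ be smooth on $\mathbb R$, and set $a=\partial_XH_0(0)\beta$. Thus $a=h_b*\beta$ in case (D) and $a=h_1'*\beta$ in case (A). Assume that for all $k$ and $s'\le s$,
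\begin{equation}\label{eq:hyp}
\beta^{(k)}\lesssim\eps^{-11M},\quad\eps^{11M}\le a\le\eps^{-11M},\quad a^{(k)}\lesssim a,\quad a(s')\le2e^{c_0(s-s')}a(s).
\end{equation}
There are series $z=\sum\eps^jz_j$, $\sigma=\sum\eps^j\sigma_j$ and $G=H\beta+\eps\tilde H\sigma$, with coefficients depending only on $\beta$, such that
\[
\alpha_0e^{z_0}=a,\qquad\sigma_0=a(\fa(f)-\log a),\qquad z_j^{(k)}\lesssim1,\qquad\sigma_j^{(k)}\lesssim a,
\]
and with the following property. Let $\tilde u$ equal $\Psi(x-z;z',\dots)$ for $x\le\ell$ and $Le^{-x}G(\eps x,s)$ for $x\ge2\ell$, with a smooth interpolation in between. Then $\tilde u$ satisfies \eqref{eq:mf} up to an error $\eps^{15M}e^{-x}$. This holds for $-3\ell\le x\le bL$ in case (D), and for $-3\ell\le x\le L+3\ell$ in case (A).
\end{proposition}

In case (A), the coefficients of $G$ are extended beyond $X=1$ by their Taylor polynomials of degree $4J$.

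\begin{proof}
Tempered operators preserve the class of functions all of whose derivatives are $\lesssim a$. To see this, split the kernel \eqref{eq:temp} at $t=\ell$. The last condition in \eqref{eq:hyp} handles $t\le\ell$, and the rest is negligible.

We solve formally
\begin{equation}\label{eq:match}
\varphi[z]=\partial_XH(0)\beta+\eps\,\partial_X\tilde H(0)\sigma[z],
\end{equation}
and put $\sigma=\sigma[z]$. The order $0$ gives $z_0$. The order $j$ expresses $az_j$ through tempered operators, applied to $a$ times polynomials in $z_0,\dots,z_{j-1}$ and their derivatives. The bounds on $z_j$ and $\sigma_j$ follow by induction.

Expand $e^z\Pi(x-z)$ and $LG(\eps x,s)$ in powers of $\eps$. Both series solve \eqref{eq:lin} and have coefficients polynomial in $x$. They have the same value and slope at $x=0$, by \eqref{eq:match} and because $H(0)=0$ and $\tilde H(0)=1$. The lowest coefficient of their difference is a polynomial annihilated by $e^{-\partial_x}-1+\partial_x$. It is therefore affine, hence zero. So the two series coincide.

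Since $z=O(\log L)$, the difference between $e^x\Psi(x-z)$ and $e^z\Pi(x-z)$ is negligible for $\ell-1\le x\le2\ell+1$. By Taylor's formula, the two expressions for $e^x\tilde u$ and their first derivatives differ there by $\lesssim\eps^{J-1-11M}$. Taylor's formula gives the same bound for the error of each expression in its own region, the term $e^xS(\tilde u)$ being negligible for $x\ge\ell-1$. This suffices because $J=30M$.
\end{proof}

\section{Identities for the path of the front}\label{sec:flux}

\subsection{The front follows a smooth path}

\begin{proposition}\label{prop:reg}
On $\cG$ there is a smooth function $z$ such that, for $s'\le s$ in $I_*$ and each $k\geq1$,
\begin{equation}\label{eq:adm}
|z(s)|\le3M\log L,\qquad|z^{(k)}(s)|\le\ell^{C_k},\qquad e^{z(s')}\le3\eps_0^{-\delta}e^{z(s)} .
\end{equation}
Moreover, for $s\in I_*$ and $|x|\le\ell$,
\begin{gather}
u_n(t)=\Psi(x-z(s);z'(s),\dots)+O(\eps^{14M}e^{-x}),\label{eq:shape}\\
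F(t)=\lfloor vt+z(s)+O(\eps^{10M})\rfloor .\label{eq:F}
\end{gather}
\end{proposition}

\begin{proof}
Take $\Omega=\ell$. Summing (G2) over time shows that, for $s\ge1$ and $-2\ell+1\le x\le L-2\ell$, we may replace $u_n$ by a continuous function satisfying $u_n'=e^{-1}f(u_{n-1})$. Both the replacement and the equation hold up to $e^{-x}$ times a negligible error. Let $s_n=\eps^2t_n$ be the time at which $x=bL$ for bin $n$.

We first interpolate the values $\eps U_n(t_n)$ smoothly. Let $D=L^2/\ell$. The nonlinear term is negligible on $[\ell,L-2\ell]$, and so is the probability that $X$ travels a distance $(1-b)L/2$ within time $3D$. Hence, for $t_n-t'\in[D,3D]$, Duhamel's formula shows that $U_n(t_n)$ is negligibly close to the value at $t=t_n$ of
\[
\sum_{m:\ \ell\le m-vt'\le L-2\ell}U_m(t')\int_{-\pi}^\pi\exp\big(i\phi(bL-m+vt')+(t-t')\fm(i\phi)\big)\frac{d\phi}{2\pi}.
\]
We have $|\fm(i\phi)|\le C(\phi^2+\eps^2)$ and $\Re\fm(i\phi)\le C\eps^2-c'\phi^2$. So the $k$th derivative in $t$ of this expression is $O(L\eps^{-2M}D^{-k})$. A partition of unity now gives $\beta$ such that $\beta^{(k)}\lesssim\eps^{-2M}$, and $\beta(s_n)-\eps U_n(t_n)$ is negligible for $3\le s_n\le\max I_*$. We make $\beta$ equal to $1$ at distance $1$ from this range.

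By Poisson summation, $a=h_b*\beta$ and each of its derivatives differ negligibly from those of
\[
\frac{\eps^2}v\sum_{n\in\mathbb Z}h_b(s-s_n)\beta(s_n).
\]
The weights $\beta(s_n)$ are non-negative up to a negligible error. By (G3) they are at least $\eps^{M+1}/2$ until $\min I_*$. The monotonicity of $e^{c_bt}h_b(t)$, the choice of $b$ and \eqref{eq:h} give \eqref{eq:hyp}, with $\eps^{2M}\le a\le C\eps^{-2M}$. Case (D) of Proposition \ref{prop:app} provides $\tilde u$, and a path $z$ satisfying \eqref{eq:adm}.

As $f$ is $1$-Lipschitz, \eqref{eq:duh} applies to $Y_n=e^x|u_n-\tilde u|$ on $[-\ell,bL]$, from $s=3$ until $\max I_*$, with $\eta=2\eps^{15M}$. Indeed $G(b,s)=\beta(s)$, so $Y_n$ is negligible on entry. The inflow at the left end is negligible because of the weight $e^{-\ell}$. Since $b<1$, Lemma \ref{lem:kernel} makes the contribution of the initial values negligible for $s\ge\ell/2$. This proves \eqref{eq:shape}. Then \eqref{eq:F} follows from $\Psi(0)=1$ and $\Phi'(0)<0$.
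\end{proof}

The lattice is removed by averaging in time. If $\phi$ is bounded and $1$-periodic, and $k$ is smooth and supported in $I_*$, then $J$ integrations by parts give
\begin{equation}\label{eq:avg}
\int\phi(vL^2s+z(s))k(s)\,ds=\int_0^1\phi\cdot\int k+O\Big(\eps^J\|\phi\|_\infty\max_{i\le J}\|k^{(i)}\|_\infty\Big).
\end{equation}

\subsection{Test functions and the flux}

From now on $\Omega=\eps_0^{-\delta}$. Let $\chi$ be a fixed smooth function of integral one, with vanishing moments of orders $1,\dots,q$, rescaled to be supported in $[0,1/\Omega]$.

Let $g$ be a probability measure on $I_*$. We write $g(A)=\int A\,dg$ and
\[
\bar g(s)=g([s,\infty))+\eps_0^{10M},\qquad\beta=\chi*\bar g(-\,\cdot\,).
\]
The function $h_1'*\bar g(-\,\cdot\,)$ is non-decreasing and at least $\eps_0^{10M}$, and its derivatives are controlled by \eqref{eq:h}. Convolution with $\chi$ changes it and its derivatives by $O(\Omega^{-q})$. So \eqref{eq:hyp} holds, and we apply case (A) of Proposition \ref{prop:app} \emph{with the profile $f_*$}.

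Set $W(X,s)=G(1-X,-s)$. Let $w^g(x,s)$ be $\tilde u(L-x,-s)$, multiplied by a smooth cutoff equal to $1$ on $[-\ell,L+\ell]$ and supported in $[-2\ell,L+2\ell]$. Since $Ne^{-L}=\eps^3$,
\begin{equation}\label{eq:wW}
Nw^g(x,s)=\eps^2e^xW(\eps x,s)\qquad\text{for }|x|\le\ell .
\end{equation}
The coefficients $W_j$ do not depend on $\eps$, and $W_0(0,\cdot)=g*\chi(-\,\cdot\,)$. The kernels \eqref{eq:temp} vanish for $t<0$, so
\begin{equation}\label{eq:W}
\partial_X^i\partial_s^kW_j(0,s)\lesssim\bar g(s),\qquad Ne^{-x}w^g(x,s)\lesssim\bar g(s).
\end{equation}

The function $\beta$ is eventually equal to $1+\eps_0^{10M}$. Every step in the solution of \eqref{eq:match} preserves convergence to a constant at rate $e^{-s/4}$. Therefore:
\begin{equation}\label{eq:stat}
\begin{gathered}
\text{for $s\le\min\operatorname{supp}g-T/2$, the functions $\partial_X^iW_j$ and $Ne^{-x}w^g$ are}\\
\text{within $\eps^{11M}$ of limits that depend neither on $s$ nor on $g$.}
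\end{gathered}
\end{equation}

A \emph{window} for $g$ is a smooth function $\vartheta$ supported in $I_*$. It rises from $0$ to $1$ on a unit interval and falls back on another, with fixed shapes, and it equals $1$ within distance $T/2+1$ of the support of $g$.

Put $\kappa(\xi)=e^\xi(S(\Psi(\xi))-S(\Psi(\xi+1)))$. The coefficients of this series decay exponentially at $\pm\infty$, and the leading one, $\kappa_0$, has integral $\bar\kappa>0$. For a path $\zeta$, let $\cJ_j(\zeta)$ be the coefficient of $\eps^j$ in
\begin{equation}\label{eq:defJ}
\int\vartheta(s)e^{\zeta(s)}\int\frac{\kappa(\xi;\zeta'(s),\dots)}{\bar\kappa}\,W\big(\eps(\xi+1+\zeta(s)-\log\bar\kappa),s\big)\,d\xi\,ds .
\end{equation}
The \emph{flux} is
\[
\cJ^{g,\vartheta}(\zeta)=g(e^\zeta)+\sum_{j=1}^{J-1}\eps^j\cJ_j(\zeta).
\]

We call $\zeta$ \emph{admissible} if $|\zeta|\le9M\log L$ and $\zeta$ differs by a constant from a function satisfying \eqref{eq:adm}. For such a path,
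\begin{equation}\label{eq:dom}
\bar g(s)e^{\zeta(s)}\le4\Omega\,g(e^\zeta),\qquad\text{hence}\quad\cJ_j(\zeta)\lesssim g(e^\zeta)\quad\text{and}\quad\cJ^{g,\vartheta}(\zeta)>0 .
\end{equation}
On $\cG$ we set $A=\bar\kappa e^z$, with $z$ from Proposition \ref{prop:reg}.

\begin{proposition}\label{prop:flux}
If $\vartheta$ is a window for both $g$ and $\tilde g$, and $|y|\le5M\log L$, then
\[
\E\big[e^{-\cJ^{g,\vartheta}(\log A-y)};\cG\big]=\E\big[e^{-\cJ^{\tilde g,\vartheta}(\log A-y)};\cG\big]+O(\eps^K).
\]
\end{proposition}

\begin{proof}
Let $t_0$ and $t_1$ be the first and last integer times at which $\vartheta(\eps^2t)=1$. Put $w_n(t)=w^g(x-y,s)$. Its restriction to $[t_0,t_1]$ is a slowdown. Away from the cutoff, it satisfies
\[
-w_n'=e^{-1}(1-e^{-w_{n+1}})+O(\eps^{15M}e^{x-y-L}).
\]
On $\cG$ no ball reaches the right cutoff, and the left cutoff contributes negligibly to all the sums below. Define
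\begin{align*}
B(t)&=N\sum_n(u_n-u_{n+1})w_n,\\
\jmath(t)&=\frac Ne\sum_n\big(S(u_n)-S(u_{n+1})\big)(1-e^{-w_{n+1}}).
\end{align*}

Bin $n+1$ receives balls at rate $r_{n+1}=(N/e)(f(u_n)-f(u_{n+1}))$. By Girsanov's formula, $\log(d\P^w/d\P)$ is $\int\sum_nr_n(1-e^{-w_n})\,dt$ minus the sum of the jumps of $B$. That sum is $B(t_1)-B(t_0)-N\int\sum_n(u_n-u_{n+1})w_n'\,dt$. So on $\cG$,
\[
\log\frac{d\P^w}{d\P}=B(t_0)-B(t_1)-\int_{t_0}^{t_1}\jmath+O(\eps^M).
\]
By (G1) and \eqref{eq:W}, $B(t_1)$ and $\int_{t>t_1}\vartheta\jmath$ are $O(\eps^M)$. By \eqref{eq:stat}, $B(t_0)+\int_{t<t_0}\vartheta\jmath$ is within $O(\eps^M)$ of an $\cF_{t_0}$-measurable variable $\Xi$ that does not depend on $g$. Thus
\[
\frac{d\P^w}{d\P}=\exp\Big(\Xi-\int\vartheta\jmath\,dt+O(\eps^M)\Big)\qquad\text{on }\cG .
\]

In $\jmath$ the bins with $|x|>\ell/2$ contribute negligibly, because $S(u_n)\le\min(Cu_n^2,L^3)$. For the other bins we insert \eqref{eq:shape} and \eqref{eq:wW}, and expand to order $J$ in $\eps$. Each term is a sum over $\xi\in\mathbb Z-vt-z(s)$, which \eqref{eq:avg} turns into an integral. This gives the expansion of \eqref{eq:defJ} at $\zeta=\log A-y$. Its leading term is $g(e^\zeta)+O(\eps^M)$ for large $q$, by the vanishing moments of $\chi$. Hence $\int\vartheta\jmath\,dt=\cJ^{g,\vartheta}(\log A-y)+O(\eps^M)$.

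By Proposition \ref{prop:good}, on $\cG_0$,
\[
\E\big[e^{-\cJ^{g,\vartheta}(\log A-y)}\mathbf 1_\cG\,\big|\,\cF_{t_0}\big]=e^{-\Xi}(1+O(\eps^K)).
\]
The left side is at most $1$, and $\Xi$ is the same for $\tilde g$. Taking expectations concludes the proof.
\end{proof}

\section{Expansion to all orders}\label{sec:all}

To close the identities of Proposition \ref{prop:flux}, we write the corrections in $e^{-\cJ}$ as mixtures of exponentials. Let $|g'|$ be the mass of a positive measure $g'$. For a signed measure $\nu$ on such measures, put $\|\nu\|=\int(1+|g'|)\,|\nu|(dg')$. This norm is submultiplicative under convolution.

\begin{lemma}\label{lem:exp}
Let $p_1,\dots,p_k$ be fixed polynomials, with $k\ge1$. Let $\gamma_i\lesssim\bar g$ be functions supported in an interval $I$ whose $1$-neighbourhood lies in $I_*$. Set
\[
\cR(\zeta)=e^{-g(e^\zeta)}\prod_{i=1}^k\int\gamma_i(s)e^{\zeta(s)}p_i(\zeta(s),\zeta'(s),\dots)\,ds .
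\]
There is a signed measure $\nu$, independent of $\eps$, with total mass zero and $\|\nu\|\lesssim1$, such that
\[
\cR(\zeta)=\int e^{-g'(e^\zeta)}\nu(dg')+O(\eps^K)
\]
for all admissible $\zeta$. It is carried by measures $g'\ge g$ for which $g'-g$ is supported within distance $1$ of $I$.
\end{lemma}

\begin{proof}
Write $A=e^\zeta$ in this proof. Fix one factor and a time $s$, and put $\lambda_0=\bar g(s)$. The derivatives of $\zeta$ are polynomials in the ratios $A^{(j)}/A$. We replace $A^{(j)}$ by a finite difference of step $1/\Omega$, accurate to order $q$. The integrand becomes a combination, with coefficients $\lesssim1$, of terms
\[
\lambda_0A(s)\,\zeta(s)^m\prod_{i=1}^r\frac{A(s_i)}{A(s)},\qquad\text{where }A(s_i)\le2A(s).
\]
By solving a triangular system, we find a polynomial $p$ such that $\int_0^\infty(\lambda a)^{r+1}e^{-\lambda a}p(\log\lambda)\,d\lambda/\lambda=(\log a)^m$ for all $a>0$. With $\bar\lambda=\lambda\vee\lambda_0$, the term above equals
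\[
\int_0^\infty\frac{\lambda_0}{\bar\lambda}\,\big[\bar\lambda A(s)\big]\big[\lambda A(s)\big]\prod_{i=1}^r\big[\lambda A(s_i)\big]\,e^{-\lambda A(s)}p(\log\lambda)\frac{d\lambda}\lambda .
\]

Restrict the integral to $|\log\lambda|\le11M|\log\eps_0|$. Replace each bracket $a$ by
\[
\Omega^2\sum_{i=1}^q\frac{(1-e^{-a/\Omega^2})^i}i ,
\]
which lies in $[0,a]$ and differs from $a$ by at most $Ca(a/\Omega^2)^q$. By \eqref{eq:dom}, $a\le2\lambda A(s)+4\Omega g(A)$. The factors $e^{-\lambda A(s)}$ and $e^{-g(A)}$ absorb the powers of $\lambda A(s)$ and $g(A)$. So the total error is $\lesssim\Omega^{-q}+\eps^{2M}$, which is $O(\eps^K)$ for large $q$.

Expanding the products defines $\nu$. The resulting function vanishes at $A=0$, so $\nu$ has mass zero. The mass added to $g$ is $O(\bar\lambda)$, and $(\lambda_0/\bar\lambda)(1+\bar\lambda)\le3$. Hence $\|\nu\|\lesssim1$.
\end{proof}

Set $\cM(g)=\E[g(A)^\theta;\cG]$, and let $g_r$ be the translate of $g$ by $r$. We write $K'$ for exponents of the form $(1-\theta_0)K/2-C$, with $C$ independent of $K$.

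\begin{proposition}\label{prop:solve}
For every probability measure $g$ on $I_1$ there is a polynomial $m(g)$ in $\eps$, of degree bounded in terms of $K$ and independent of the initial configuration, such that
\[
\cM(g_r)=\big(m(g)+O(\eps^{K'})\big)\cM(\delta_{\ell+r})\qquad\text{for }r\in[0,2],\ \theta\in[0,\theta_0].
\]
It is analytic in $\theta$, and $m(g)-1\lesssim\eps$ for $|\theta|\le1$.
\end{proposition}

\begin{proof}
For $1\le j\le K$, let $\vartheta_j$ be the shortest window common to all measures on $I_j$. For $g$ supported in $I_j$, expand $\exp(-\sum_{i\geq1}\eps^i\cJ_i)$ to order $2K$ and apply Lemma \ref{lem:exp} to each term. By \eqref{eq:dom},
\begin{equation}\label{eq:rep}
e^{-\cJ^{g,\vartheta_j}(\zeta)}=e^{-g(e^\zeta)}+\int e^{-g'(e^\zeta)}\nu_g(dg')+O(\eps^K).
\end{equation}
Here $\nu_g$ is a polynomial in $\eps$ of bounded degree, has mass zero, satisfies $\|\nu_g\|\lesssim\eps$, and is carried by measures on $I_{j+1}$.

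Put $\nu=\delta_g+\nu_g-\delta_{\tilde g}-\nu_{\tilde g}$ with $\tilde g=\delta_\ell$, and
\[
\Delta(y)=\E\Big[\int\exp(-e^{-y}g'(A))\,\nu(dg');\cG\Big].
\]
For $|y|\le5M\log L$, Proposition \ref{prop:flux} gives $\Delta(y)=O(\eps^K)$. For smaller $y$ it is negligible, since $|g'|\geq1$. By \eqref{eq:mom}, \eqref{eq:adm} and \eqref{eq:F}, we have $\E[\sup_{I_*}A;\cG]\le L^C$. As $\nu$ has mass zero, this gives $|\Delta(y)|\le L^Ce^{-y}$, which we use for $y>\frac K2\log L$.

We integrate in $y$ by means of
\begin{equation}\label{eq:mellin}
\frac\theta{\Gamma(1-\theta)}\int_{\mathbb R}\big(1-e^{-ae^{-y}}\big)e^{\theta y}\,dy=a^\theta .
\end{equation}
The result, which is trivial for $\theta=0$, is
\[
\cM(g)=\cM(\delta_\ell)+\int|g'|^\theta\,\cM(g'/|g'|)\,(\nu_{\delta_\ell}-\nu_g)(dg')+O(\eps^{K'}).
\]
Define $m_{K+1}=1$ and, for $g$ on $I_j$,
\[
m_j(g)=1+\int|g'|^\theta\,m_{j+1}(g'/|g'|)\,(\nu_{\delta_\ell}-\nu_g)(dg').
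\]
The errors $e_j=\sup_g|\cM(g)-m_j(g)\cM(\delta_\ell)|$ satisfy $e_{K+1}\le L^C$ and $e_j\le\eps^{1/2}e_{j+1}+C\eps^{K'}$. So $e_1=O(\eps^{K'})$, and we take $m=m_1$. Translating all measures and windows by $r$ leads to the same $m$.

It remains to make the error relative. Propositions \ref{prop:good} and \ref{prop:reg}, applied with $K=1$, show that $F(t)-vt\ge-C\log L$ for $s\in[\ell,\ell+2]$ with probability at least $1/2$. Hence $\cM(\delta_{\ell+r})\ge L^{-C}$.
\end{proof}

To pass to infinite time we use the renovation idea of \cite{FK}.

\begin{lemma}\label{lem:add}
The limits $V_N$, $D_N$ and $\Lambda_N$ exist. Up to $O(1/N)$, they equal the limits $V$, $D$ and $\Lambda$ of $t^{-1}\E F(t)$, $t^{-1}\Var F(t)$ and $t^{-1}\log\E e^{\theta F(t)}$, for the process started from an infinite bin at $0$. Moreover,
\[
|\E F(t)-Vt|\le L^C,\qquad\big|\sqrt{\Var F(t)}-\sqrt{Dt}\big|\le L^C .
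\]
\end{lemma}

\begin{proof}
Each move preserves the coordinatewise order on $(u_n)$. Let $\xi_1,\xi_2,\dots$ be the types of the moves after time $t$, and let $F'$ be the position in the process that they drive from an infinite bin at $0$. Put $R=\lceil N\rceil\vee\sup_i(\xi_i-i+1)$. Under these moves, a bin holding $R$ balls behaves like an infinite one. So
\begin{equation}\label{eq:add}
|F(t+t')-F(t)-F'(t')|\le Y_t,
\end{equation}
where $Y_t$ is the distance, at time $t$, from the front to the $R$th rightmost ball. Also $\P(R>Nu)\le CNe^{-c'u}$.

Since $Y_t\le R$, the same comparison in discrete time writes $Z_{m+m'}$ as a sum of independent copies of $Z_m$ and $Z_{m'}$, minus a non-negative error that is bounded in $L^2$ for fixed $N$. Subadditivity gives $\Lambda_N$, and $\E Z_m=meV_N/N+O(1)$. Repeated halving gives $\Var Z_m=O(m)$. The variance is then additive up to $O(\sqrt{m+m'})$, so $D_N$ exists. Conditioning on the Poisson number of moves gives
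\[
V=V_N,\qquad D=D_N+eV_N^2/N,\qquad\Lambda=(N/e)\big(e^{e\Lambda_N/N}-1\big).
\]
By \eqref{eq:crude}, $V$ and $\Lambda$ are at most $1$ for $\theta\le1$, so the differences are $O(1/N)$.

We now bound $Y_t$ in terms of $L$. Let $\tau\ge L^2$, and apply the normalization \eqref{eq:norm} at time $(t-\tau)_+$. By \eqref{eq:crude}, the front at time $t$ exceeds $3\tau$ with probability at most $e^{-\tau}$. If $t>\tau$, then $Nu_0$ grows at least like a Yule process until it is of order $N$, and linearly afterwards. So $Nu_0(t)\ge c'N\tau\ge R$ outside an event of probability $CNe^{-c'\tau}$. If $t\le\tau$, then $u_0$ is infinite. Thus $\P(Y_t>3\tau)\le Ce^{-c'\tau}$, and $\E Y_t^2\le L^C$.

By \eqref{eq:add}, doubling $t$ multiplies the mean of $F(t)$ by $2$ and its standard deviation by $\sqrt2$, up to errors $L^C$. Iterating gives the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
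Let $\lambda(\theta,\eps)$ be the Taylor polynomial of degree $2K$ of the logarithm at $1$, evaluated at $m(\delta_{\ell+1})$. It is a polynomial in $\eps$ of bounded degree, analytic in $\theta$, and $\lambda\lesssim\eps$ for $|\theta|\le1$.

Let $r$ be an independent random variable with a smooth density supported in $[0,1]$. Let $\hat F_n$ be the value of $F(t)-vt$ at $t=(\ell+n+r)L^2$. By \eqref{eq:F}, \eqref{eq:avg} and \eqref{eq:mom}, for $n=0,1$,
\[
\E e^{\theta\hat F_n}=\bar\kappa^{-\theta}\int_0^1e^{-\theta x}dx\cdot\E\,\cM(\delta_{\ell+n+r})+O(\eps^{K'}).
\]
Proposition \ref{prop:solve} then gives $\E e^{\theta\hat F_1}=e^{\lambda+O(\eps^{K'})}\E e^{\theta\hat F_0}$. This holds for every initial configuration, and it is unaffected by relabelling the bins. By the Markov property at times $L^2,2L^2,\dots$,
\begin{equation}\label{eq:iter}
\log\E e^{\theta\hat F_n}=n\lambda(\theta,\eps)+\log\E e^{\theta\hat F_0}+O(n\eps^{K'}).
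\end{equation}
We start from an infinite bin at $0$ and let $n\to\infty$, to get
\begin{equation}\label{eq:La}
L^2(\Lambda_N(\theta)-\theta v)=\lambda(\theta,\eps)+O(\eps^{K'}),\qquad\theta\in[0,\theta_0].
\end{equation}

Next take $n=\lfloor\eps^{-K'/20}\rfloor$. By \eqref{eq:crude} and $F\geq0$, the third derivatives in $\theta$ of the terms of \eqref{eq:iter} are $O((nL^3)^3)$ on $[0,1/(nL^3)]$. Finite differences of step $\eps^{K'/3}$ give
\[
\E\hat F_n=n\,\partial_\theta\lambda(0,\eps)+O(L^C),\qquad\Var\hat F_n=n\,\partial_\theta^2\lambda(0,\eps)+O(L^C).
\]
By \eqref{eq:add}, $\hat F_n-(F(nL^2)-vnL^2)$ has second moment at most $L^C$. So Lemma \ref{lem:add} yields
\begin{equation}\label{eq:VD}
\begin{aligned}
L^2(V_N-v)&=\partial_\theta\lambda(0,\eps)+O(L^Cn^{-1/2}),\\
L^2D_N&=\partial^2_\theta\lambda(0,\eps)+O(L^Cn^{-1/2}).
\end{aligned}
\end{equation}

It remains to remove the dependence of $\lambda$ on $\eps_0$. We argue as in Campanato's characterization of smooth functions. Let $\lambda^{(i)}$ correspond to $\eps_0=2^{-i}$, and let $\eps\in[2^{-i-2},2^{-i-1}]$. By \eqref{eq:La}, $\lambda^{(i)}-\lambda^{(i+1)}$ is $O(\eps^{K'})$ for $\theta\in[0,\theta_0]$, and it is bounded in the unit disc. By the two-constants theorem it is $O(\eps^k)$ for $|\theta|\le\theta_0$, where $k$ is an integer that tends to infinity with $K$.

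The degrees are bounded, so the coefficients of $\eps^j$ in $\lambda^{(i)}$ and $\lambda^{(i+1)}$ differ by $O(2^{-i(k-j)})$. For $j<k$ they converge to an analytic function $\lambda_j(\theta)$, and for $j\ge k$ they are $O(i2^{i(j-k)})$. Therefore
\[
\lambda^{(i)}(\theta,\eps)=\sum_{j<k}\lambda_j(\theta)\eps^j+O(\eps^k|\log\eps|)
\]
uniformly for $|\theta|\le\theta_0$ and $\eps\in[2^{-i-2},2^{-i}]$. Since $\lambda\lesssim\eps$, we have $\lambda_0=0$. We insert this in \eqref{eq:La} and \eqref{eq:VD}, and expand $v$. As $K$ and $\theta_0$ are arbitrary and asymptotic expansions are unique, the theorem follows.
\end{proof}

\section{Computation of $\Lambda_3$ and $\Lambda_4$}\label{sec:coef}

Fix $\theta\in(0,\theta_0)$, take $K$ large, and write $O_k$ for a term $\lesssim\eps^k$. Let $\vartheta=\vartheta_1$. On the interval where it rises, $\vartheta'$ is a probability density, whose mean we denote by $\bar s$. Let $\bar\xi=\bar\kappa^{-1}\int\xi\kappa_0(\xi)\,d\xi$, and put
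\[
x_1=\bar\xi+1-\log\bar\kappa+\log\pi^2-\fa(f_*).
\]
For a probability measure $g$, define $b_g(s)=\pi^{-2}\int h_1(t-s)\,g(dt)$ and
\[
\tau(g)=\pi^2\Big(\int s\,dg-\bar s\Big)-\frac32,\qquad\cH(g)=\pi^2\int b_g\log b_g\,ds .
\]

\begin{lemma}\label{lem:flat}
We have $x_1=\gamma-c$. If $\zeta$ is constant then, up to $O(\eps^Me^\zeta)$,
\begin{equation}\label{eq:J1}
\cJ_1(\zeta)=e^\zeta\big(\tau(g)(\zeta+x_1)+\cH(g)\big).
\end{equation}
For admissible $\zeta$, on the interval where $\vartheta$ rises, the coefficient of $\vartheta(s)$ in \eqref{eq:defJ} is
\begin{equation}\label{eq:jinf}
\jmath_\infty(s)=e^{\zeta(s)}\Big(\eps\pi^2\big(\zeta(s)+x_1-\tfrac{\pi^2}3\eps\big)+O_3\Big).
\end{equation}
\end{lemma}

\begin{proof}
For small $r>0$, equation \eqref{eq:wave} gives
\begin{align*}
\int e^{(1-r)\xi}S(\Phi(\xi))\,d\xi&=e^r(e^{-r}-1+r)\Big(\frac{\alpha_0}{r^2}+\frac{\alpha_1}r+O(1)\Big)\\
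&=\frac{\alpha_0}2\Big(1+r\Big(\frac{\alpha_1}{\alpha_0}+\frac23\Big)+O(r^2)\Big).
\end{align*}
Multiplying by $1-e^{r-1}$ gives $\int e^{-r\xi}\kappa_0$. So $\bar\kappa=\alpha_0(e-1)/(2e)$ and $-\bar\xi=\alpha_1/\alpha_0+\frac23-\frac1{e-1}$. This proves $x_1=\gamma-c$.

In reversed time, $\partial_XW_0(0,\cdot)$ and $a$ are obtained from $\beta'$ by the multipliers $-k\cot k$ and $k/\sin k$, where $k^2=\pi^2-2\omega$. Both equal $\pi^2/\omega-\frac32+O(\omega)$. So both functions integrate against $\vartheta$ to $\tau(g)+O(\eps^{2M})$, and $a(-s)=\pi^2b_g(s)+O(\eps^{2M})$. Since $H(1)=\omega$ and $\tilde H(1)=-e^\sd$, we have $G_1(1,\cdot)=-\sigma_0=a(\log a-\fa(f_*))$. This gives \eqref{eq:J1}.

For \eqref{eq:jinf} we may take $\beta=1$ and $\omega=0$, by \eqref{eq:stat}. Then
\[
G(X)=\pi(1+O(\eps^2))e^{\sd(X-1)}\sin\pi X+\eps\sigma e^{\sd X}\cos\pi X .
\]
By \eqref{eq:cauchy} and \eqref{eq:match}, $\sigma=\pi^2e^{-\sd}(\fa(f_*)-\log\pi^2+\sd)+O(\eps^2)$. Hence
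\[
W(X)=\pi^2\big(X+\eps(\log\pi^2-\fa(f_*)-\sd)\big)+O((|X|+\eps)^3).
\]
We conclude with \eqref{eq:zero} and $\kappa=\kappa_0+O(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coef}]
Write $\cJ=\cJ^{\delta_\ell,\vartheta}$, $\tau=\tau(\delta_\ell)$, $\cH=\cH(\delta_\ell)$ and $P=P(\theta)$. Let $\mathbb E$ be a multiple of $\E[\,\cdot\,;\cG]$, and set
\[
\langle\cR\rangle=\frac\theta{\Gamma(1-\theta)}\,\mathbb E\int_{-5M\log L}^{\frac K2\log L}\cR(\log A-y)\,e^{\theta y}\,dy .
\]
We choose the multiple so that $\langle1-e^{-\cJ}\rangle=1$. As in the proof of Proposition \ref{prop:solve}, the integrals of the explicit functionals below may be extended to $\mathbb R$.

Let $\cR$ be as in Lemma \ref{lem:exp}. That lemma, \eqref{eq:mellin} and $m(g)=1+O_1$ show that $\langle\cR\rangle$ may be computed with $A\equiv1$, up to $O_1$. The integrals that then arise are moments of a gamma variable $\Upsilon$ of parameter $1-\theta$. By Lemma \ref{lem:flat}, $\log\Upsilon+x_1$ has mean $-P$ and variance $P'=\psi'(1-\theta)$.

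\emph{The law of $A$ to first order.} We expand $\langle1-e^{-\cJ^{g,\vartheta}}\rangle$ using \eqref{eq:J1}. By Proposition \ref{prop:flux},
\begin{equation}\label{eq:first}
\mathbb E\,g(A)^\theta=1+\eps\theta\big(P\tau(g)-\cH(g)\big)+O_2 .
\end{equation}
This extends to all $g$ on $I_2$, because using the window $\vartheta_2$ only adds a constant to $\tau(g)$.

Draw $s$ from the density $\vartheta'$ on the rising interval, include this average in $\mathbb E$, and put $r=A(s)/A(\ell)$. For $g=(1-w)\delta_\ell+w\delta_s$, the average of $\tau(g)$ is $\tau-w(\tau+\frac32)$. Since $\ell-s\ge T$, the average of $\cH(g)$ is, up to $O(\eps^M)$,
\[
(1-w)\cH+\tau(1-w)\log(1-w)+2\int_0^\infty(1-w\Theta)\log(1-w\Theta)\,dt .
\]
For $h\in[0,1]$ define
\[
\mathcal K_h\phi=\int_0^1\big(\phi(1-uh)-\phi(1)+uh\,\phi'(1)\big)\frac{du}{u^2(1-u)^\theta}.
\]
For $\phi(r)=(1-w+wr)^\theta$, the binomial series gives
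\[
\mathcal K_h\phi=-\theta\big((1-wh)\log(1-wh)+wh\big).
\]
As $2\int\Theta=\frac32$, formula \eqref{eq:first} says that these functions satisfy
\begin{equation}\label{eq:two}
\mathbb E[A(\ell)^\theta\phi(r)]=\phi(1)+\eps\mathcal L\phi+O_2,
\end{equation}
where
\[
\mathcal L\phi=\theta(P\tau-\cH)\phi(1)+\big((1-P)(\tau+\tfrac32)+\cH\big)\phi'(1)+\tau\mathcal K_1\phi+2\int_0^\infty\mathcal K_{\Theta(t)}\phi\,dt .
\]

We need \eqref{eq:two} for $\phi(r)=r(P-\log r)$. Apply the proof of Lemma \ref{lem:exp} at the fixed time $s$ to $e^{\zeta(s)}(\zeta(s)+x_1)\exp(-e^{\zeta(\ell)})$, and integrate by \eqref{eq:mellin}. This approximates $\phi$ by a mixture, of total variation $\lesssim1$, of the preceding functions. The error is $O(\eps^{K'})$ on the left side of \eqref{eq:two}, and also uniformly on $[\eps^M,2]$. The mixture is $\lesssim1$ on $[0,2]$, and its third derivative is $\lesssim1$ near $1$. By finite differences, its first two derivatives near $1$ approximate those of $\phi$ to a high power of $\eps$. So the error on $\mathcal L\phi$ is $O_1$, and \eqref{eq:two} holds for this $\phi$.

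For this function $\phi(1)=P$, $\phi'(1)=P-1$, and
\[
\phi(1-u)-\phi(1)+u\phi'(1)=-\sum_{k\ge2}\frac{u^k}{k(k-1)} .
\]
Therefore $2\int\mathcal K_\Theta\phi=-Q(\theta)$. An integration by parts gives
\[
\mathcal K_1\phi=-\int_0^1r^{1-\theta}\,d\Big(\frac{\log r}{1-r}\Big)=1-(1-\theta)P'.
\]

\emph{The growth rate.} Let $\eta=1/\lceil L^2\rceil$. By \eqref{eq:rep} and Proposition \ref{prop:solve}, translating both $\delta_\ell$ and $\vartheta$ by $\eta$ multiplies $\langle1-e^{-\cJ}\rangle$ by $m(\delta_{\ell+\eta})+O(\eps^{K'})$. Iterating that proposition $1/\eta$ times shows that this factor is $e^{\eta\lambda}+O(\eps^{K'})$. By Proposition \ref{prop:flux}, translating the measure back has no effect. Only the translation of the window remains. It changes $\cJ$ by $-\eta\int\vartheta'\jmath_\infty$ to first order in $\eta$, the falling interval being controlled by \eqref{eq:W}. Thus
\[
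\lambda=-\big\langle e^{-\cJ}\jmath_\infty(s)\big\rangle+O_3 .
\]

We insert \eqref{eq:jinf} and $e^{-\cJ}=\exp(-e^{\zeta(\ell)})(1-\eps\cJ_1+\cdots)$. The term containing $\cJ_1$ may be computed with $A\equiv1$. With $\Sigma=\log\Upsilon+x_1$, we get
\[
\frac\lambda{\pi^2\theta}=\eps\,\mathbb E[A(\ell)^\theta\phi(r)]+\eps^2\Big(\frac{\pi^2}3+\E\big[\Upsilon(\tau\Sigma^2+\cH\Sigma)\big]\Big)+O_3 .
\]
The identity $\E[\Upsilon k(\Sigma)]=\E[(1-\theta)k(\Sigma)+k'(\Sigma)]$ shows that the last expectation is
\[
\tau\big((1-\theta)(P^2+P')-2P\big)+\cH\big(1-(1-\theta)P\big).
\]
On the other hand, the values found above give
\[
\mathcal L\phi=-\tau\big((1-\theta)(P^2+P')-2P\big)-\cH\big(1-(1-\theta)P\big)-\tfrac32(P-1)^2-Q(\theta).
\]
The terms in $\tau$ and $\cH$ cancel, and we are left with
\[
\lambda=\pi^2\theta\Big(\eps P+\eps^2\Big(\frac{\pi^2}3-\frac32(P-1)^2-Q(\theta)\Big)\Big)+O_3 .
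\]
Together with \eqref{eq:La} and \eqref{eq:v}, this gives $\Lambda_3$ and $\Lambda_4$ on $(0,1)$, hence in the unit disc.
\end{proof}

\end{document}
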